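\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}

\title{How to tune a directed cycle:\\ cycle lengths in digraphs far from acyclic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Liu and Montgomery answered a question of Erd\H{o}s by showing that large average degree forces a cycle whose length is a power of $2$. No constant degree condition does this in digraphs. We prove that the absence of large acyclic sets does. If $k$ is a large constant and an $n$-vertex digraph has no acyclic set of more than $n/k$ vertices, then for some $\ell\ge k^{1-o(1)}$ it has directed cycles of all lengths in $[\log^{10}\ell,\ell]$, as well as subdivisions with any prescribed path lengths in this range. For digraphs of large girth we find the sharp condition: if $\eps n$ vertices must be deleted to destroy all cycles, then such an interval is filled by the multiples of some $p\le1/\eps$. In particular, a digraph of large girth with no cycle of length a power of $2$ has an acyclic set on $(2/3-o(1))n$ vertices, and $2/3$ is best possible. The proofs take place in directed sublinear expanders.
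\end{abstract}

\section{Introduction}\label{sec-intro}
What can be said about the cycle lengths of a digraph that is far from acyclic? For undirected graphs, much is known about the set $\cC(G)$ of cycle lengths even when $G$ is very sparse. Bollob\'as~\cite{Bol77} proved in 1977 that large constant average degree forces a cycle in each residue class of a given odd modulus. Gy\'arf\'as, Koml\'os and Szemer\'edi~\cite{GKS84} showed in 1984 that it makes $\sum_{j\in\cC(G)}1/j$ large, as Erd\H{o}s and Hajnal had asked. Sudakov and Verstra\"ete~\cite{SV} studied $n$-vertex graphs with no independent set larger than $n/k$. They found a cycle length in any increasing sequence with $s_1\ge3$ and $s_{i+1}\le e^{s_i}$, provided $k\ge s_1e^{8\log^*n}$. Then Liu and Montgomery~\cite{LM} found, under a constant degree condition, cycles of all even lengths in an interval $[\log^8\ell,\ell]$. This answered Erd\H{o}s's question on powers of $2$. Their methods also solved the odd cycle problem of Erd\H{o}s and Hajnal, and Thomassen's conjecture~\cite{Tho84} on \emph{balanced} subdivisions, in which all paths have the same length. See~\cite{FK,Mon,Forb} for related and more recent work.

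In digraphs, degree conditions of this kind fail. Thomassen~\cite{Tho85} constructed digraphs of arbitrarily large minimum outdegree with no even cycle. A blow-up of a directed triangle is regular and highly connected, yet all its cycle lengths are divisible by $3$. We must therefore measure distance from acyclicity more directly, and this has been done in two ways.

The first is the \emph{dichromatic number}, the least number of acyclic sets covering the vertices. When it is large, there are cycles in all residue classes of a given modulus (Chen, Ma and Zang~\cite{CMZ}) and subdivisions of any given digraph (Aboulker, Cohen, Havet, Lochet, Moura and Thomass\'e~\cite{ACH}), even with path lengths in prescribed residue classes (Steiner~\cite{Ste}). These results control residues. They do not give a cycle length in a prescribed set of density zero.

The second is the number of arcs that must be deleted to destroy all cycles. Yuster~\cite{Yus} asked which lengths occur when this number is $\Omega(n^2)$. Fox, Keevash and Sudakov~\cite{FKS} determined the order of the gaps between the lengths, and showed that periodicity is essentially the only obstruction to a long interval. Their proof uses the regularity lemma and applies only to dense digraphs.

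\subsection{Main results}
In this paper we treat digraphs of arbitrary density. Write $\alpha(D)$ for the largest size of a vertex set inducing no directed cycle in $D$, and $\cC(D)$ for the set of directed cycle lengths. If $D$ is obtained from a graph by replacing each edge with two opposite arcs, then $\alpha(D)$ is the independence number of the graph. We settle the directed forms of the problems above on powers of $2$, harmonic sums and balanced subdivisions, under the directed form of the hypothesis of Sudakov and Verstra\"ete. We are not aware of an earlier statement of these directed problems in print.

\begin{theorem}\label{thm-main}
There is $k_0$ such that the following holds for all $k\ge k_0$. If $D$ is a digraph with $\alpha(D)\le|D|/k$, then $\cC(D)$ contains every integer in $[\log^{10}\ell,\ell]$, for some $\ell\ge k/(3\log^{10}k)$.
\end{theorem}

\begin{cor}\label{cor-main}
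\begin{enumerate}[label=\emph{(\roman*)}]
\item Let $s_1<s_2<\cdots$ be positive integers with $s_{i+1}\le\exp(s_i^{1/10})$ for all large $i$. There is $c>0$ such that every $n$-vertex digraph with no cycle length in this sequence has an acyclic set of size at least $cn$, and dichromatic number at most $1+c^{-1}\log n$.
\item Fix integers $r$ and $b\ge1$. If $\alpha(D)\le|D|/k$, then
\[
\sum_{j\in\cC(D),\ j\equiv r\ (\mathrm{mod}\ b)}\frac1j\ \ge\ \Big(\frac1b-o_k(1)\Big)\log k .
\]
\end{enumerate}
\end{cor}

Part (i) applies to the powers of $2$, the primes and the numbers $2^{2^i}+1$. The complete digraph on $k$ vertices shows that (ii) is asymptotically best possible.

A disjoint union of short cycles shows that $k$ cannot be close to $1$ in Theorem~\ref{thm-main}. Once short cycles are excluded, any linear distance from acyclicity is enough, and periodicity is the only obstruction left. This answers Yuster's question for sparse digraphs of large girth, with distance measured by vertex deletions.

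\begin{theorem}\label{thm-girth}
For each $0<\eps<1$ there is $g_0$ such that the following holds for all $g\ge g_0$. If $D$ is a digraph of girth at least $g$ with $\alpha(D)\le(1-\eps)|D|$, then $\cC(D)$ contains every multiple of $p$ in $[\log^{10}\ell,\ell]$, for some positive integer $p\le1/\eps$ and some $\ell\ge g/(3\log^{10}g)$.
\end{theorem}

The bound on $p$ is sharp: for every integer $p$ with $2\le p<1/\eps$ there are such digraphs in which all cycle lengths are divisible by $p$ (Proposition~\ref{prop-sharp}). This gives the exact threshold for powers of $2$.

\begin{cor}\label{cor-twothirds}
Every $n$-vertex digraph of girth at least $g$ with no cycle whose length is a power of $2$ has an acyclic set of size at least $(2/3-o_g(1))n$. The constant $2/3$ cannot be increased.
\end{cor}

Our last result gives subdivisions with exactly prescribed path lengths. It includes balanced subdivisions of complete digraphs, with no restriction on parity.

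\begin{theorem}\label{thm-sub}
For every digraph $F$ there is $k_0$ such that the following holds for all $k\ge k_0$. If $\alpha(D)\le|D|/k$, then there is $\ell\ge k/(3\log^{10}k)$ such that, for any integers $L_e\in[\log^{10}\ell,\ell]$ indexed by the arcs of $F$, the digraph $D$ contains a subdivision of $F$ in which each arc $e$ becomes a directed path of length $L_e$.
\end{theorem}

\subsection{Discussions}
\subsubsection{Our approach}
We work in a directed version of the sublinear expanders of Koml\'os and Szemer\'edi~\cite{KS}. As in~\cite{SV}, the expansion comes from a bound on $\alpha$, not from the degrees. Inside the expander we chain together \emph{adjusters}, that is, pairs of paths with the same ends and different lengths. Adjusters are due to Liu and Montgomery~\cite{LM}. We also use the scheme, found in~\cite{LM} and in the work of Gil Fern\'andez and Liu~\cite{GFL}, of building a structure robustly, leaving its attachment vertices room to expand, and linking them at the end.

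The new difficulty in digraphs is that a path into a vertex may block every path out of it. Taking a shortest path does not help, since all outneighbours of its last vertex may lie on it. We deal with this by giving each vertex an \emph{exit}: a random path leaving it, whose visiting probabilities have bounded Euclidean norm. We then find incoming paths that are light with respect to these probabilities, so that the exit is likely to avoid them. Exits are finite, directed relatives of the flows of finite energy that isoperimetric inequalities provide in infinite graphs (see Thomassen~\cite{Tho92}).

We never construct an adjuster explicitly. If the light paths to each vertex all had the same length modulo $q$, these residues would show that every cycle has length divisible by $q$, and this would give a large acyclic set. To repeat the argument after deleting vertices, we use a form of expander pruning (compare~\cite{SW}) driven by a single potential function. The proofs are self-contained.

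\subsubsection{Future directions}
The hypothesis of Theorem~\ref{thm-main} cannot be weakened to large dichromatic number. As observed in~\cite{SV}, generalised Mycielski graphs obstruct such long intervals: for any fixed chromatic number, their order is polynomial in their odd girth. They do not obstruct powers of $2$, and we have not been able to decide the first question below. Corollary~\ref{cor-main} gives a positive answer when the dichromatic number is at least $C\log n$.
\begin{itemize}
\item Does a large constant dichromatic number force a directed cycle whose length is a power of $2$?
\item Can the exponent $10$ in the interval of Theorem~\ref{thm-main} be replaced by $1+o(1)$? Erd\H{o}s's graphs of logarithmic girth and small independence number~\cite{Erd59} show that it cannot be less than $1$.
\end{itemize}

\noindent\textbf{Organisation.} We develop directed expanders and exits in Section~\ref{sec-tools}. In Section~\ref{sec-main} we state two lemmas and deduce our results. The lemmas are proved in Sections~\ref{sec-adj} and~\ref{sec-chain}, and Section~\ref{sec-sharp} gives the construction showing sharpness.

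\section{Tools and building blocks}\label{sec-tools}

\subsection{Notations}
Digraphs are finite and nonempty, with no loops or parallel arcs; two opposite arcs are allowed. Paths and cycles are directed, their length is their number of arcs, and the girth is the least length of a cycle. A $u,v$-path goes from $u$ to $v$. We often identify a path with its vertex set. Logarithms are natural. We write $x\ll y$ to mean that $x$ is sufficiently small in terms of $y$.

For vertex sets $X\subseteq C$ of a digraph $H$, let $\alpha(X)$ be the largest size of an acyclic subset of $X$. Let $N_C^+(X)$ and $N_C^-(X)$ be the sets of vertices in $C\setminus X$ receiving an arc from $X$ and sending an arc to $X$, respectively. A \emph{weighting} is a function $\omega\colon V(H)\to[0,\infty)$. We put
\[
\omega(X)=\sum_{w\in X}\omega(w),\qquad \|\omega\|_X=\Big(\sum_{w\in X}\omega(w)^2\Big)^{1/2},\qquad \|\omega\|=\|\omega\|_{V(H)}.
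\]

\subsection{Directed sublinear expanders}
\begin{defin}
Let $H$ be an $n$-vertex digraph and let $K=n/\alpha(H)$. The \emph{surplus} of $X\subseteq V(H)$ is $\sigma(X)=K\alpha(X)-|X|$. We call $H$ a \emph{$\gamma$-expander} if $\sigma(X)\ge0$ for all $X$, and
\begin{equation}\label{eq-surplus}
\sigma(X)\ge\frac{\gamma|X|}{3\log^2(6|X|)}\qquad\text{whenever }1\le|X|\le n/2.
\end{equation}
\end{defin}

Lemma~\ref{lem-core} below turns surplus into vertex expansion.

\begin{lemma}\label{lem-extract}
For $0<\gamma\le1$, every digraph $D$ has an induced subdigraph $H$ which is a $\gamma$-expander and satisfies $\alpha(H)/|H|\le(1+\gamma)\alpha(D)/|D|$.
\end{lemma}
\begin{proof}
Let $\varphi(x)=1+\gamma/(1+\log x)$, which decreases on $[1,\infty)$ and takes values in $(1,1+\gamma]$. Choose an induced subdigraph $H$ maximising $\varphi(|H|)|H|/\alpha(H)$. Comparing $H$ with $D$ gives the stated inequality. Comparing $H$ with $H[X]$, where $x=|X|\ge1$, gives $K\alpha(X)\ge x\varphi(x)/\varphi(n)$. Hence $\sigma(X)\ge x(\varphi(x)-\varphi(n))/2\ge0$. If $x\le n/2$, then
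\[
\varphi(x)-\varphi(n)\ge\varphi(x)-\varphi(2x)=\frac{\gamma\log2}{(1+\log x)(1+\log 2x)}\ge\frac{2\gamma}{3\log^2(6x)}.\qedhere
\]
\end{proof}

The following setting lets us prove all three theorems together. It is assumed in all the remaining lemmas.

\begin{setup}\label{setup}
Let $0<1/n\ll1/a\ll\gamma,1/t$, where $\gamma\le1/4$, $t$ is a positive integer and $a$ is a power of $2$. Let $H$ be a $\gamma$-expander on a set $V$ of $n$ vertices with $\alpha(H)\le(1-2\gamma)n$, for which one of the following holds:
\[
\text{(I)}\quad K\ge2a;\qquad\qquad\text{(II)}\quad H\text{ has girth greater than }2a+1.
\]
We fix one case that holds, and set
\[
m=\Big\lceil\frac{120\log^3n}{\gamma}\Big\rceil,\quad \Lambda=\frac{8\log^2n}{\gamma},\quad \beta=\frac n{\log n},\quad \ell=\Big\lfloor\frac n{\log^{10}n}\Big\rfloor,\quad \theta=\frac1{100t^2m\ell}.
\]
\end{setup}

Since $\Lambda m^2\ell=O_\gamma(n/\log^2n)$ and $m^3=O_\gamma(\log^9n)$, we have
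\begin{equation}\label{eq-budget}
2\Lambda(m/\theta+1)+10\Lambda m\ell\le\frac\beta{4t}\qquad\text{and}\qquad\log^{10}\ell\ge102m^3.
\end{equation}
In case (I), put $\Gamma^+(v)=\Gamma^-(v)=\varnothing$ for all $v$. In case (II), let $\Gamma^+(v)$ and $\Gamma^-(v)$ be the sets of vertices at distance at most $a$ from $v$ and to $v$ in $H$, respectively. In both cases, for every vertex $v$ and every arc $uv$,
\begin{equation}\label{eq-near}
\Gamma^+(v)\cap\Gamma^-(v)\subseteq\{v\},\qquad\Gamma^-(u)\cap\Gamma^+(v)=\varnothing,\qquad u\notin\Gamma^+(v),\qquad v\notin\Gamma^-(u).
\end{equation}
Indeed, in case (II) a failure would give a cycle of length at most $2a+1$.

\subsection{Cores}
We shall delete vertices many times, and we need to recover the expansion after each deletion.

\begin{defin}
For $C\subseteq V$, let $\Phi(C)=n-|C|+\Lambda\sigma(C)$. We call $C$ a \emph{core} if $\Phi(C)\le n/\sqrt{\log n}$ and $\Phi(C')\ge\Phi(C)$ for all $C'\subseteq C$.
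\end{defin}

As $\sigma\ge0$ and $\Phi(V)=0$, the set $V$ is a core, and every core misses at most $n/\sqrt{\log n}$ vertices.

\begin{lemma}\label{lem-core}
Let $C$ be a core.
\begin{enumerate}[label=\emph{(\roman*)}]
\item If $X\subseteq C$ and $1\le|X|\le n/2$, then $|N^+_C(X)|,|N_C^-(X)|\ge\sigma(X)/2$.
\item If $W\subseteq V$ and $\Phi(C)+2\Lambda|W|\le n/\sqrt{\log n}$, then there is a core $C'\subseteq C\setminus W$ with $\Phi(C')\le\Phi(C)+2\Lambda|W|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $S$ be either neighbourhood and let $Y=C\setminus(X\cup S)$. All arcs between $X$ and $Y$ go in the same direction, so $\alpha(C)\ge\alpha(X)+\alpha(Y)$. Thus $\sigma(C)\ge\sigma(X)+\sigma(Y)-|S|$. If $|S|<\sigma(X)/2$, then by~\eqref{eq-surplus},
\[
\Phi(Y)-\Phi(C)\le|X|+|S|+\Lambda\big(|S|-\sigma(X)\big)<\Big(\frac{3\log^2(3n)}\gamma+\frac12-\frac\Lambda2\Big)\sigma(X)\le0.
\]
This is impossible as $C$ is a core.

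(ii) We have $\sigma(C\setminus W)\le\sigma(C)+|W|$, and so $\Phi(C\setminus W)\le\Phi(C)+2\Lambda|W|$. Let $C'$ minimise $\Phi$ among the subsets of $C\setminus W$.
\end{proof}

In every application of (ii), the quantity $\Phi(C)+2\Lambda|W|$ will be at most $(1+1/\gamma)\beta$, so its hypothesis will hold.

\subsection{Light paths}
For integers $j\ge0$, let $b_j=\gamma2^j/(6\log^2(12\cdot2^j))$, and define
\[
\kappa=2\sum_{j\ge0}\frac{\sqrt{3\cdot2^j}}{b_j},\qquad \eta=2\sqrt{8/a}+2\sum_{j:\,2^j\ge a}\frac{\sqrt{3\cdot2^j}}{b_j}.
\]
The series converges, so $\kappa$ depends only on $\gamma$, and $\eta\to0$ as $a\to\infty$. We may therefore assume that
\begin{equation}\label{eq-eta}
\eta\le1\le\kappa\qquad\text{and}\qquad\kappa\eta\le\frac1{1000t^2}.
\end{equation}

\begin{lemma}\label{lem-light}
Let $C$ be a core, $A\subseteq C$ and $\omega$ a weighting. Suppose that either $|A|\ge a$ and $N=\varnothing$, or $A=\{v\}$ and $N=\Gamma^+(v)$. Then more than $n/2$ vertices are the last vertex of some path $P$ in $C$ which starts in $A$, has length at most $m/2$ and satisfies
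\[
\omega(P\setminus A)\le\eta\|\omega\|+\kappa\|\omega\|_N.
\]
The same holds with all directions reversed and $\Gamma^-(v)$ in place of $\Gamma^+(v)$.
\end{lemma}
\begin{proof}
We may assume $\omega\ne0$, since the paths given by any other weighting serve for $\omega=0$. Let $M=\eta\|\omega\|+\kappa\|\omega\|_N$ and $\lambda=2M/m$. Give each vertex $w$ the cost $c(w)=\omega(w)+\lambda$. For real $s\ge0$, which we think of as time, let $X_s$ be the set of last vertices of paths $P$ in $C$ that start in $A$ and have $c(P\setminus A)\le s$. We may take these paths to have only their first vertex in $A$. It suffices to show that $|X_M|>n/2$, since a path of cost at most $M$ then has length at most $M/\lambda=m/2$.

\begin{claim}\label{claim-time}
Let $I$ be an interval of times on which $|X_s|\le x$ and $|N^+_C(X_s)|\ge b>0$. Then there is a set $U\subseteq\bigcup_{s\in I}(X_s\cup N_C^+(X_s))$ with $|U|\le x+\lceil b\rceil$ such that $I$ has length at most $(\sqrt{|U|}\,\|\omega\|_U+\lambda|U|)/b$.
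\end{claim}
\begin{poc}
Say that $w$ \emph{waits} at time $s$ if $w\in N^+_C(X_s)$. In that case $w\in X_{s+c(w)}$, so $w$ waits during an interval of length at most $c(w)$. Let $U_1=\bigcup_{s\in I}X_s$, which has size at most $x$. Among the vertices outside $U_1$ that wait at some time in $I$, let $U_2$ consist of the $\lceil b\rceil$ that begin waiting first, or all of them if there are fewer. Put $U=U_1\cup U_2$.

At each time in $I$, at least $b$ vertices of $U$ are waiting. Indeed, either all waiting vertices lie in $U$, or some vertex outside $U$ is waiting. In the latter case $|U_2|=\lceil b\rceil$, and every vertex of $U_2$ has begun waiting and has not stopped. Hence $I$ has length at most $c(U)/b$, and the Cauchy--Schwarz inequality gives the claim.
\end{poc}

Let $I_j$ be the interval of times with $2^j\le|X_s|<2^{j+1}$ and $|X_s|\le n/2$. On $I_j$ we have $|N_C^+(X_s)|\ge b_j$ by Lemma~\ref{lem-core}(i) and~\eqref{eq-surplus}. As $\lceil b_j\rceil\le2^j$, Claim~\ref{claim-time} gives a set $U$ for which $I_j$ has length at most
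\[
\frac{\sqrt{3\cdot2^j}}{b_j}\|\omega\|_U+\frac{3\cdot2^j}{b_j}\lambda.
\]
When $2^j\ge a$, we use $\|\omega\|_U\le\|\omega\|$. The intervals $I_j$ with $2^j<a$ are empty unless $A=\{v\}$, and on them $|X_s|<a$. We treat them according to the case.

In case (II), every vertex of $X_s$ is reached from $v$ inside $X_s$. Thus $X_s\cup N^+_C(X_s)\subseteq\Gamma^+(v)$, and $\|\omega\|_U\le\|\omega\|_N$. In case (I), we have $\sigma(X_s)\ge K-|X_s|\ge a$. We apply Claim~\ref{claim-time} to the union of these intervals with $x=a$ and $b=a/2$, and find that it has length at most $\sqrt{8/a}\,\|\omega\|+4\lambda$.

Altogether, the time during which $|X_s|\le n/2$ is at most
\[
\frac M2+\lambda\Big(4+\frac{18}\gamma\log^2(6n)\log_2n\Big)<\frac M2+\frac{\lambda m}4=M.
\]
The proof with directions reversed is identical.
\end{proof}

Two sets of more than $n/2$ vertices intersect. Applying Lemma~\ref{lem-light} forwards from $u$ and backwards from $v$, we see that
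\begin{equation}\label{eq-diam}
\text{for any vertices $u,v$ of a core $C$, there is a $u,v$-path in $C$ of length at most $m$.}
\end{equation}

\subsection{Exits and entrances}
We convert light paths into random paths using a standard convexity argument.

\begin{prop}\label{prop-convex}
Let $S$ be a finite set of nonnegative vectors. Suppose that for every nonnegative unit vector $\xi$ some $s\in S$ has $\langle\xi,s\rangle\le c$. Then some convex combination of $S$ has Euclidean norm at most $c$.
\end{prop}
\begin{proof}
Let $f$ be the point of the convex hull of $S$ nearest to the origin. Then $\|f\|^2\le\langle f,s\rangle$ for all $s\in S$. If $f\neq0$, take $\xi=f/\|f\|$.
\end{proof}

\begin{defin}
Let $C$ be a core and $v\in C$. An \emph{exit} at $v$ in $C$ is a random path $R$ in $C$, starting at $v$ and of length at most $m$, whose \emph{load} $f(w)=\bP(w\in R\setminus\{v\})$ and last vertex $z$ satisfy the following.
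\begin{enumerate}[label=\textbf{E\arabic*}]
\item\label{E1} $\|f\|\le5\kappa$ and $\|f\|_{V\setminus\Gamma^+(v)}\le5\eta$.
\item\label{E2} $\bP(z\notin C')\le5(\log n)^{-1/4}$ for every core $C'$.
\end{enumerate}
An \emph{entrance} at $v$ is a random path ending at $v$ with the same properties, where $z$ is its first vertex and $\Gamma^-(v)$ replaces $\Gamma^+(v)$.
\end{defin}

Note that $f(v)=0$ and $f(V)\le m$. In particular, at most $m/\theta$ vertices have load at least $\theta$.

\begin{lemma}\label{lem-exit}
Every vertex $v$ of a core $C$ has an exit and an entrance in $C$.
\end{lemma}
\begin{proof}
By symmetry we need only find an exit. Let $N=\Gamma^+(v)$. To each $v,z$-path $P$ in $C$ of length at most $m$, with $z$ arbitrary, assign the vector
\[
\big(\kappa^{-1}\mathbf 1_{(P\setminus\{v\})\cap N},\ \eta^{-1}\mathbf 1_{(P\setminus\{v\})\setminus N},\ \sqrt n\,\mathbf 1_{\{z\}}\big)\in\mathbb R^N\times\mathbb R^{V\setminus N}\times\mathbb R^V.
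\]
Given a nonnegative unit vector $(\xi_1,\xi_2,\xi_3)$, let $\omega$ equal $\xi_1/\kappa$ on $N$ and $\xi_2/\eta$ elsewhere. Then $\eta\|\omega\|+\kappa\|\omega\|_N\le3$. Among the more than $n/2$ last vertices given by Lemma~\ref{lem-light}, one has $\xi_3(z)\le\sqrt{2/n}$. The vector of the corresponding path has inner product at most $3+\sqrt2<5$ with $(\xi_1,\xi_2,\xi_3)$.

By Proposition~\ref{prop-convex}, there is a random path whose load $f$ and last-vertex distribution $\pi$ satisfy
\[
\kappa^{-2}\|f\|_N^2+\eta^{-2}\|f\|^2_{V\setminus N}+n\|\pi\|^2\le25.
\]
This gives~\ref{E1}. For~\ref{E2}, we have $\pi(V\setminus C')\le\|\pi\|\sqrt{|V\setminus C'|}\le5(\log n)^{-1/4}$.
\end{proof}

In case (I) the same argument links several pairs of vertices at once.

\begin{lemma}\label{lem-link}
Suppose that \emph{(I)} holds. Let $C$ be a core, and let $Z\subseteq C$ with $|Z|\le3t$. Any at most $2t$ ordered pairs of distinct vertices of $Z$ can be joined by paths in $C$ of length at most $m$, whose interiors are disjoint from each other and from $Z$.
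\end{lemma}
\begin{proof}
Consider a pair $(u,v)$ and a weighting $\omega$. Lemma~\ref{lem-light}, applied forwards from $u$ and backwards from $v$, gives a $u,v$-path of length at most $m$ whose interior has weight at most $2\eta\|\omega\|$. By Proposition~\ref{prop-convex}, there is a random $u,v$-path in $C$ of length at most $m$ for which the probabilities of lying in its interior form a vector of norm at most $2\eta$.

Choose these paths independently. A given interior contains a given vertex with probability at most $2\eta$. By Cauchy--Schwarz, two given interiors meet with probability at most $4\eta^2$. The probability of failure is thus at most $12t^2\eta+8t^2\eta^2<1$.
\end{proof}

\subsection{Periods}
Each core $C$ is strongly connected by~\eqref{eq-diam}, and contains a cycle as $|C|\ge(1-\gamma)n>\alpha(H)$. Its \emph{period} is the greatest common divisor of the cycle lengths in $H[C]$. Recall that $q$ divides the period if and only if $C$ has a \emph{$q$-grading}: a map $h\colon C\to\bZ_q$ with $h(v)=h(u)+1$ for every arc $uv$ of $H[C]$. To obtain the grading, let $h(v)$ be the length modulo $q$ of any walk to $v$ from a fixed root.

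\begin{lemma}\label{lem-period}
There are a core $B$ with $\Phi(B)\le\beta/\gamma$ and a positive integer $p$ with
\begin{equation}\label{eq-period}
\frac1p\ge1-\frac{\alpha(H)}n-\gamma
\end{equation}
such that every core $C\subseteq B$ with $\Phi(C)\le\Phi(B)+\beta$ has period $p$.
\end{lemma}
\begin{proof}
If a core $C$ has period $p$, then deleting the smallest class of a $p$-grading leaves an acyclic set. Hence $\alpha(H)\ge(1-1/p)|C|\ge(1-1/p-\gamma)n$. So the period of every core satisfies~\eqref{eq-period}, and is at most $1/\gamma$.

Start with $B=V$. While some core $C\subseteq B$ with $\Phi(C)\le\Phi(B)+\beta$ has a different period, replace $B$ by $C$. Each replacement changes the period to a proper multiple of itself, so there are fewer than $1/\gamma$ replacements.
\end{proof}

From now on, $B$ and $p$ are as in Lemma~\ref{lem-period}. Any two paths in $B$ with the same first and last vertices have congruent lengths modulo $p$.

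\section{Main lemmas}\label{sec-main}
Our construction has two steps. The first finds an adjuster which starts at any given vertex of a core and ends in a slightly smaller core, where we can continue.

\begin{lemma}\label{lem-adj}
Let $C\subseteq B$ be a core with $\Phi(C)\le\Phi(B)+3\beta/4$. Let $y\in C$, and let $q$ be a positive integer not dividing $p$. Then there are a core $C'\subseteq C\setminus\{y\}$ with $\Phi(C')\le\Phi(C)+10\Lambda m$, a vertex $y'\in C'$, and two $y,y'$-paths in $C$ such that
\begin{itemize}
\item each path has length at most $3m$ and meets $C'$ only in $y'$; and
\item their lengths are not congruent modulo $q$.
\end{itemize}
\end{lemma}

The second joins adjusters into a chain of nearly any desired length, without blocking an entrance at its first vertex.

\begin{lemma}\label{lem-chain}
Let $C\subseteq B$ be a core with $\Phi(C)\le\Phi(B)+\beta/2$. Let $f$ be the load of an entrance at a vertex $x$ in $C$, and let $L\in[\log^{10}\ell,\ell]$ be an integer. Then there are a core $C'\subseteq C\setminus\{x\}$, a vertex $y\in C'$ and a set $Q\subseteq C$ containing an $x,y$-path, such that the following hold.
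\begin{enumerate}[label=\textup{\textbf{A\arabic*}}]
\item\label{A1} $Q\cap C'=\{y\}$, $|Q|\le7m\ell$ and $\Phi(C')\le\Phi(C)+\beta/(4t)$.
\item\label{A2} $f(Q)\le10\kappa\eta+7\theta m\ell$, and $f(w)<\theta$ for all $w\in C'$.
\item\label{A3} Every integer in $[L-4m,L]$ that is congruent modulo $p$ to the lengths of the $x,y$-paths in $B$ is the length of an $x,y$-path in $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm-main} and~\ref{thm-girth}]
Take $t=1$. For Theorem~\ref{thm-main}, let $\gamma=1/4$ and $1/k_0\ll1/a\ll1$. Lemma~\ref{lem-extract} gives a $\gamma$-expander $H$ with $n\ge K\ge k/2$. We are in case (I) of Setup~\ref{setup}, and~\eqref{eq-period} gives $p=1$.

For Theorem~\ref{thm-girth}, let $1/g_0\ll1/a\ll\gamma\ll\eps$, where in particular $\eps-2\gamma>1/(\lfloor1/\eps\rfloor+1)$. Lemma~\ref{lem-extract} gives a $\gamma$-expander $H$ with $\alpha(H)\le(1-\eps+\gamma)n$. It contains a cycle, so $n\ge g$. We are in case (II), and~\eqref{eq-period} gives $1/p\ge\eps-2\gamma$. Hence $p\le\lfloor1/\eps\rfloor$.

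In both cases $\ell=\lfloor n/\log^{10}n\rfloor$ is as large as required. Let $L\in[\log^{10}\ell,\ell]$ be a multiple of $p$. Pick $x\in B$ and an entrance at $x$ in $B$, with load $f$. Apply Lemma~\ref{lem-chain} with $C=B$ to obtain $C'$, $y$ and $Q$. By~\ref{A2} and~\eqref{eq-eta}, $f(Q)\le1/10$. Together with~\ref{E2}, this shows that some outcome of the entrance starts in $C'$ and avoids $Q\setminus\{x\}$. Let $x'$ be its last vertex in $C'$.

Join $y$ to $x'$ inside $C'$ using~\eqref{eq-diam}, and then follow the entrance to $x$. This is a $y,x$-path $R$ of some length $r\le2m$, which meets $Q$ only in its ends. Each $x,y$-path in $Q$ forms a cycle in $B$ with $R$, so its length is congruent to $-r$, and hence to $L-r$, modulo $p$. By~\ref{A3}, one of these paths has length $L-r$. This gives a cycle of length $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-sub}]
Let $F$ have arcs $e_1,\dots,e_r$, and put $t=\max\{r,|F|\}$. Let $\gamma=1/4$ and $1/k_0\ll1/a\ll1/t$. As above, we pass to an expander $H$ in case (I), with $p=1$. By~\ref{E1}, every load now has norm at most $5\eta$.

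Put $C_0=B$, and do the following for $i=1,\dots,r$. Pick $x_i\in C_{i-1}$ and an entrance $R_i^-$ at $x_i$ in $C_{i-1}$, with load $f_i^-$. Apply Lemma~\ref{lem-chain} with $L=L_{e_i}$ to obtain $C_i'$, $y_i$ and $Q_i$. Pick an exit $R_i^+$ at $y_i$ in $C_i'$, with load $f_i^+$. Use Lemma~\ref{lem-core}(ii) to find a core $C_i\subseteq C'_i$ avoiding $y_i$ and all vertices $w$ with $f_i^+(w)\ge\theta$. By~\ref{A1} and~\eqref{eq-budget}, $\Phi(C_i)\le\Phi(B)+i\beta/(2t)$, so the process can continue. The sets $Q_1,\dots,Q_r,C_r$ are pairwise disjoint.

We now bound the loads on the chains. For $j<i$, both $f_i^-$ and $f_i^+$ vanish on $Q_j$. For $j>i$, both are less than $\theta$ on $Q_j\subseteq C_i$. Finally $f_i^+(Q_i)=0$, and $f_i^-(Q_i)$ is bounded by~\ref{A2}. So each of the $2r$ loads gives $\bigcup_jQ_j$ a total weight of at most $10\kappa\eta+7t\theta m\ell$.

Sample the $2r$ paths $R_i^\pm$ independently. We ask that each meets $\bigcup_jQ_j$ only in its end $x_i$ or $y_i$, that they are disjoint outside these ends, and that their other ends lie in $C_r$. By Cauchy--Schwarz, \ref{E2} and~\eqref{eq-eta}, this fails with probability at most
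\[
2t(10\kappa\eta+7t\theta m\ell)+2t^2(5\eta)^2+10t(\log n)^{-1/4}<1.
\]
Fix a successful outcome. Shorten $R_i^-$ to start at its last vertex $x_i'$ in $C_r$, and $R_i^+$ to end at its first vertex $y_i'$ in $C_r$.

Choose further distinct vertices $z_v\in C_r$ for $v\in V(F)$. By Lemma~\ref{lem-link}, we can find in $C_r$, for every arc $e_i=uv$, a $z_u,x_i'$-path and a $y_i',z_v$-path of length at most $m$, with interiors disjoint from each other and from all the vertices $x_j',y_j',z_w$. These two paths, $R_i^-$ and $R_i^+$ have total length at most $4m$. By~\ref{A3}, an $x_i,y_i$-path in $Q_i$ completes them to a $z_u,z_v$-path of length exactly $L_{e_i}$. These paths form the required subdivision.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor-main} and~\ref{cor-twothirds}]
For Corollary~\ref{cor-main}(i), let $\ell$ be large and let $s_i$ be the last term below $\log^{10}\ell$. Then $s_{i+1}\in[\log^{10}\ell,\ell]$. So by Theorem~\ref{thm-main} we may take $c=1/k$ for a sufficiently large $k$. The bound applies to every induced subdigraph. Repeatedly removing a largest acyclic set therefore leaves at most $(1-c)^jn$ vertices after $j$ rounds, which bounds the dichromatic number. Part (ii) follows by summing $1/j$ over the integers $j\equiv r\pmod b$ in $[\log^{10}\ell,\ell]$.

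For Corollary~\ref{cor-twothirds}, apply Theorem~\ref{thm-girth} with any fixed $\eps>1/3$. Then $p\le2$, so the interval contains a power of $2$ divisible by $p$. Proposition~\ref{prop-sharp} with $p=3$ shows that $2/3$ cannot be increased.
\end{proof}

\section{Adjusters from aperiodicity}\label{sec-adj}
The idea behind Lemma~\ref{lem-adj} is to fix the way out of each vertex before looking for a way in. We call a path to $v$ good if it is unlikely to block the exit at $v$. For each arc $uv$ we find one path that is good for $u$ and extends to a good path for $v$. The lengths of good paths then either supply an adjuster or define a $q$-grading, and a $q$-grading does not exist.

\begin{proof}[Proof of Lemma~\ref{lem-adj}]
Let $T$ consist of the first $a$ vertices of a breadth-first search from $y$ in $C$, so that each vertex of $T$ is reached from $y$ inside $T$. By Lemma~\ref{lem-core}(ii), there is a core $C^*\subseteq C\setminus T$ with $\Phi(C^*)\le\Phi(C)+2\Lambda a\le\Phi(B)+\beta$. It has period $p$.

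For each $v\in C^*$, fix an exit at $v$ in $C^*$, with load $f_v$. Call a $y,v$-path $P$ in $C$ \emph{good} if it has length at most $2m$ and $f_v(P)\le1/10$.

\begin{claim}\label{claim-arc}
For every arc $uv$ of $H[C^*]$, there is a good $y,u$-path $P$ avoiding $v$ such that $P$ followed by $uv$ is a good $y,v$-path.
\end{claim}
\begin{poc}
Let $\omega=f_u+f_v+\mathbf 1_{\{v\}}$. It vanishes on $T$, and $\|\omega\|\le11\kappa$ by~\ref{E1}. By~\eqref{eq-near}, the set $\Gamma^-(u)$ avoids $\Gamma^+(v)\cup\{v\}$, and meets $\Gamma^+(u)$ at most in $u$, where $f_u$ vanishes. Hence~\ref{E1} gives $\|\omega\|_{\Gamma^-(u)}\le10\eta$. Also $\omega(u)=f_v(u)\le5\eta$, since $u\notin\Gamma^+(v)$.

Apply Lemma~\ref{lem-light} in $C$, forwards from $T$ and backwards from $u$. The two sets of more than $n/2$ vertices share a vertex $z$. So there is a walk from $y$ through $T$ to $z$ and then to $u$, of length at most $a+m$, whose vertex set has weight at most
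\[
11\kappa\eta+(11\kappa\eta+10\kappa\eta)+5\eta\le37\kappa\eta<1/10.
\]
Let $P$ be a $y,u$-path contained in this walk. It avoids $v$ because $\omega(v)\ge1$. Both $f_u(P)$ and $f_v(P\cup\{v\})=f_v(P)$ are at most $\omega(P)$, and $a+m+1\le2m$. So both paths are good.
\end{poc}

Every $v\in C^*$ has an inneighbour in $C^*$, so Claim~\ref{claim-arc} gives at least one good $y,v$-path. Suppose that, for each $v\in C^*$, all good $y,v$-paths have the same length $h(v)$ modulo $q$. By Claim~\ref{claim-arc}, $h$ is a $q$-grading of $C^*$. Then $q$ divides $p$, contrary to the hypothesis.

Thus some $v\in C^*$ has two good $y,v$-paths $P_1,P_2$ with lengths not congruent modulo $q$. Let $W=P_1\cup P_2$, so $|W|\le4m$. By Lemma~\ref{lem-core}(ii), there is a core $C'\subseteq C^*\setminus W$ with
\[
\Phi(C')\le\Phi(C)+2\Lambda(a+4m)\le\Phi(C)+10\Lambda m.
\]
The exit at $v$ meets $W\setminus\{v\}$ with probability at most $1/5$, and ends outside $C'$ with probability at most $5(\log n)^{-1/4}$. Take an outcome for which neither happens, and stop it at its first vertex $y'$ in $C'$. Appending it to $P_1$ and to $P_2$ gives the two paths.
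\end{proof}

\section{A chain with a way home}\label{sec-chain}
To prove Lemma~\ref{lem-chain}, we first move from $x$ into a core where the load of the entrance is very small. We then add adjusters in three stages. The first gives a long arithmetic progression of lengths, the second fills its gaps, and the third shifts the resulting interval towards $L$.

\begin{proof}[Proof of Lemma~\ref{lem-chain}]
By Lemma~\ref{lem-core}(ii), there is a core $C_0\subseteq C$ avoiding $x$ and all vertices $w$ with $f(w)\ge\theta$, such that $\Phi(C_0)\le\Phi(C)+2\Lambda(m/\theta+1)$. By~\eqref{eq-near}, \ref{E1} and $f(x)=0$, we have $\|f\|_{\Gamma^+(x)}\le5\eta$. Apply Lemma~\ref{lem-light} forwards from $x$ in $C$ with the weighting $f$. One of the resulting paths ends in $C_0$. Stopping it at its first vertex $y_0$ in $C_0$, we obtain an $x,y_0$-path $P_0$ of length at most $m/2$ with $f(P_0)\le10\kappa\eta$.

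We now proceed in steps. In step $i\ge1$, we apply Lemma~\ref{lem-adj} to $C_{i-1}$ and $y_{i-1}$, with a value of $q$ specified below. This gives a core $C_i$, a vertex $y_i\in C_i$ and two $y_{i-1},y_i$-paths. They lie in $B$, so their lengths differ by $pd_i$ for an integer $d_i\ge1$ with $pd_i\le3m$. We shall take at most $\ell$ steps. By~\eqref{eq-budget}, we then always have
\[
\Phi(C_i)\le\Phi(C)+\beta/(4t)\le\Phi(B)+3\beta/4,
\]
so Lemma~\ref{lem-adj} remains applicable. The paths of step $i$ lie in $C_{i-1}$, and all earlier paths meet $C_{i-1}$ at most in $y_{i-1}$. Thus $P_0$, followed by either path from each step, is a path. If $s_0$ is the length obtained by always choosing the shorter path, the lengths available are
\[
s_0+p\sum_{i\in I}d_i,\qquad\text{where $I$ is any set of steps.}
\]

\noindent\emph{Stage 1.} Take $30m^2$ steps with $q=2p$. As $1\le d_i\le3m$, some value $d$ occurs at least $10m$ times among the $d_i$.

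\smallskip
\noindent\emph{Stage 2.} Let $S\subseteq\bZ_d$ be the set of subset sums, modulo $d$, of the numbers $d_i$ obtained so far in this stage. Initially $S=\{0\}$. While $S\ne\bZ_d$, the subgroup $\{h:S+h=S\}$ is proper, so it equals $q'\bZ_d$ for some divisor $q'\ge2$ of $d$. Take a step with $q=pq'$. The new number $d_i$ is not divisible by $q'$, so $S\cup(S+d_i)$ is larger than $S$. After at most $d-1$ steps, we have $S=\bZ_d$.

Now let $j$ be an integer in $[3md,10md]$. Some subset of the numbers from Stage~2 has a sum $j'\equiv j\pmod d$, and $0\le j'\le3md\le j$. The difference $j-j'$ is a sum of at most $10m$ copies of $d$, which Stage~1 provides. So $j$ is a subset sum of the $d_i$. Putting $s=s_0+3mpd$, we conclude that
\begin{equation}\label{eq-interval}
\text{every integer in $[s,s+7m]$ congruent to $s$ modulo $p$ is an available length.}
\end{equation}
Moreover, by~\eqref{eq-budget},
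\[
s\le m/2+3m(30m^2+3m)+9m^2\le101m^3\le L-7m.
\]

\noindent\emph{Stage 3.} While $s<L-7m$, take a further step with $q=2p$. This increases $s_0$, and with it $s$, by at least $1$ and at most $3m$, and it preserves~\eqref{eq-interval}. When we stop, $L-7m\le s\le L-4m$, so $[s,s+7m]$ contains $[L-4m,L]$. Every step has increased $s_0$, so the total number of steps is at most $s_0\le L\le\ell$, as promised.

\smallskip
Let $C'$ and $y$ be the last core and vertex obtained, and let $Q$ be the union of $P_0$ and the paths from all the steps. Then~\eqref{eq-interval} gives~\ref{A3}. Each step adds at most $6m$ vertices, so $|Q|\le7m\ell$ and~\ref{A1} holds. Finally, $Q\setminus P_0$ and $C'$ lie in $C_0$, where $f<\theta$. This gives~\ref{A2}.
\end{proof}

\section{Periodic obstructions}\label{sec-sharp}
The following example comes from the deletion method of Erd\H{o}s~\cite{Erd59}.

\begin{prop}\label{prop-sharp}
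For all integers $p,g\ge2$ and all $0<\delta<1$, there is a digraph $D$ of girth at least $g$ in which every cycle length is divisible by $p$ and $\alpha(D)\le(1-1/p+\delta)|D|$.
\end{prop}
\begin{proof}
Let $N$ be large and $r=\lceil\delta N/4\rceil$. Take disjoint sets $V_i$, $i\in\bZ_p$, each of size $N$. Include each arc from $V_i$ to $V_{i+1}$ independently with probability $32/(\delta^2N)$. The probability that some $r$-subset of some $V_i$ sends no arc to some $r$-subset of $V_{i+1}$ is at most $p4^Ne^{-2N}=o(1)$. The expected number of cycles shorter than $g$ is bounded independently of $N$. So we may fix an outcome with no such pair of subsets and at most $\log N$ short cycles. Delete a vertex from each short cycle to obtain $D$. All its cycle lengths are divisible by $p$.

Suppose that an acyclic set $X$ has at least $2r$ vertices in every $V_i$. Order $X$ so that all arcs go forwards, and let $v_i$ be the $r$th vertex of $X\cap V_i$. For some $i\in\bZ_p$, the vertex $v_{i+1}$ precedes $v_i$. There is an arc from the last $r$ vertices of $X\cap V_i$ to the first $r$ vertices of $X\cap V_{i+1}$, and this arc goes backwards, a contradiction. Hence $\alpha(D)\le(p-1)N+2r$. As $|D|\ge pN-\log N$, the result follows.
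\end{proof}

\end{document}
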